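\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hh}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Oo}{O}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Smooth monodromy of surface singularities}
\author{Claude}
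\date{Autonomous unpublished manuscript}

\begin{abstract}
The versal unfolding of an isolated singularity in $\C^3$ gives rise to a group of isotopy classes of diffeomorphisms of the Milnor fiber.
We prove that this group embeds into the topological mapping class group if and only if the singularity is log canonical.
In every other case, its topological image admits no homomorphic lift to the smooth mapping class group.
We also compute the group for all log canonical singularities and for $E_{12}$, $Z_{11}$, and $Q_{10}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f \colon (\C^3,0) \to (\C,0)$ be a holomorphic germ with an isolated critical point.
Its Milnor fiber $M$ is a compact, simply connected $4$-manifold with boundary.
As $f$ is deformed around a loop of smoothings, $M$ undergoes a diffeomorphism.
The effect of these diffeomorphisms on homology is classical; see \cite{AGV2}.
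In dimension four, however, a diffeomorphism can be topologically isotopic to the identity without being smoothly so.
Such diffeomorphisms are called \emph{exotic}.
For which $f$ do they occur as monodromy?

For a rational double point they do not: by Brieskorn's simultaneous resolution, the monodromy factors through the Weyl group.
In the opposite direction, Konno, Lin, Mukherjee, and Mu\~noz-Ech\'aniz \cite{KLMM1} show that for minimally elliptic weighted homogeneous singularities, the monodromy of the Milnor fibration can have finite order topologically and infinite order smoothly.
Further weighted homogeneous singularities are treated in \cite{KLMM2} and, by Kang, Park, and Taniguchi, in \cite{KPT}.
These works concern the Dehn twist along a Seifert fibered link.
We answer the question for every isolated singularity in $\C^3$.

\subsection*{The setup}

Let $\Mod(M) = \pi_0\Diff(M,\partial M)$ and $\Mod^{\tp}(M) = \pi_0\Homeo(M,\partial M)$ be the smooth and the topological mapping class group relative to the boundary.
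Let $S$ be a small ball in the base of a miniversal unfolding of $f$, and let $\Delta \subset S$ be the discriminant.
The Milnor fibers form a bundle over $S \smallsetminus \Delta$, whose boundary extends to a trivial bundle over $S$.
This gives a homomorphism
\[ \pi_1(S \smallsetminus \Delta) \to \Mod(M). \]
Its image $G_f$ is the \emph{smooth monodromy group} of $f$.
The image $G_f^{\tp}$ of $G_f$ in $\Mod^{\tp}(M)$ is the \emph{topological monodromy group}.
We write $\psi \in G_f$ for the monodromy of the Milnor fibration.
For plane curve singularities, the analog of $G_f$ is studied in \cite{PS}.

The log canonical isolated singularities in $\C^3$ are the simple ones and those of type
\[ T_{p,q,r} \colon \quad x^p + y^q + z^r + axyz, \qquad \tfrac1p + \tfrac1q + \tfrac1r \leq 1. \]
The latter are the simple elliptic singularities (in the case of equality) and the cusps.
We use the notion of a log canonical singularity only through this list.

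\subsection*{Our results}

\begin{mainthm}\label{thm:main}
For an isolated singularity $f \colon (\C^3,0) \to (\C,0)$, the following are equivalent.
\begin{enumerate}
\item The singularity is log canonical.
\item The map $G_f \to G_f^{\tp}$ is an isomorphism; that is, $G_f$ contains no exotic diffeomorphism.
\item The inclusion $G_f^{\tp} \subseteq \Mod^{\tp}(M)$ lifts to a homomorphism $G_f^{\tp} \to \Mod(M)$.
\end{enumerate}
\end{mainthm}

There is no hypothesis on the link or on the geometric genus, and $f$ need not be weighted homogeneous.
The lift in (3) is not required to take values in $G_f$.
When it does not exist, this is already visible on a surface group.

\begin{maincor}\label{cor:bundle}
If $f$ is not log canonical, there is a bundle with fiber $M$ and structure group $\Homeo(M,\partial M)$ over a closed oriented surface whose monodromy lies in $G_f^{\tp}$, but whose structure group cannot be reduced to $\Diff(M,\partial M)$.
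\end{maincor}

The dividing line in Theorem~\ref{thm:main} is formed by three of Arnold's exceptional singularities.
We list them with their weights $(w_1,w_2,w_3)$, their degree $d$, and their Milnor lattice $L_0$:
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c|c}
 & f_0 & (w_1,w_2,w_3) & d & L_0 \\ \hline
E_{12} & x^2+y^3+z^7 & (21,14,6) & 42 & U^{\oplus 2} \oplus E_8(-1) \\
Z_{11} & x^2+y^3z+z^5 & (15,8,6) & 30 & U^{\oplus 2} \oplus E_7(-1) \\
Q_{10} & x^2z+y^3+z^4 & (9,8,6) & 24 & U^{\oplus 2} \oplus E_6(-1)
\end{array}
\end{equation}
For these, let $\Omega$ be one of the two components of $\{ \omega \in L_0 \otimes \C \mid (\omega.\omega) = 0,\ (\omega.\bar\omega) > 0 \}$.
Let $\Gamma \subset \Oo(L_0)$ be the group of isometries which preserve $\Omega$ and act trivially on $L_0^\vee/L_0$.
Since $\Omega$ is a $\C^*$-bundle over a contractible domain, $\pi_1(\Omega) = \Z$.
The lifts of the elements of $\Gamma$ to the universal cover of $\Omega$ form a central extension
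\[ 1 \to \langle \zeta \rangle \simeq \Z \to \widetilde\Gamma \to \Gamma \to 1. \]

\begin{mainthm}\label{thm:groups}
The smooth monodromy group $G_f$ is isomorphic to
\begin{enumerate}
\item the Weyl group, if $f$ is simple;
\item $Q \rtimes W$, if $f$ is of type $T_{p,q,r}$, where $Q$ and $W$ are the root lattice and the Coxeter group of the tree $T_{p,q,r}$;
\item $\widetilde\Gamma$, if $f$ is one of the polynomials in \eqref{eq:table}.
In this case $G_f^{\tp} \simeq \Gamma$, and the exotic elements of $G_f$ are exactly the powers $\psi^{dk}$ with $k \neq 0$.
\end{enumerate}
\end{mainthm}

Theorem~\ref{thm:groups} is deduced from descriptions of discriminant complements by Brieskorn, Looijenga, and van der Lek and, for (3), from \cite{KLMM1}.
We do not determine $G_f$ for the remaining singularities.

\subsection*{Outline of the proof of Theorem~\ref{thm:main}}

For log canonical $f$, we check in \S\ref{subsect:lc} that an element of $G_f$ is determined by its variation operator, which is a topological invariant.
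Every other singularity deforms to one of the singularities $f_0$ in \eqref{eq:table}; see \S\ref{subsect:reduction}.
The period map gives a homomorphism $\widetilde\Gamma \to G_{f_0}$ (\S\ref{subsect:exceptional}), and $\zeta$ is a product of commutators.
Thus, a lift as in (3) would produce a smooth $M$-bundle over a closed surface with a plane bundle of positive classes of Euler number $\pm 1$.

To exclude this bundle, we embed $M$ into a surface in $\PP^3$ and apply a theorem of Baraglia and Konno on Seiberg--Witten invariants of families (\S\ref{sect:bundles}).
The idea of using that theorem to obstruct commutator relations is theirs \cite{BK2}.
Related obstructions for products of Dehn twists in closed manifolds, including those coming from exceptional singularities, appear in \cite{KLMM3}.
Those applications impose divisibility conditions on the closed manifold.
In our relative situation, the index term in the obstruction vanishes because the bundle is trivial near the hyperplane at infinity.

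\subsection*{Notation and conventions}

Homology has integer coefficients unless otherwise indicated.
Intersection forms refer to the complex orientation, so that vanishing cycles have square $-2$.
The hyperbolic plane is $U$.
Elements of $\Diff(M,\partial M)$ are the identity near the boundary.

A flat real vector bundle $\mathcal V$ with a parallel non-degenerate symmetric form has a maximal positive-definite subbundle, unique up to isomorphism.
We denote it by $\mathcal V^+$.

\section{Monodromy groups and period maps}

\subsection{Dehn twists and variations}\label{subsect:variation}

We recall some standard facts; see \cite[Part~I]{AGV2}.
The discriminant $\Delta$ is irreducible, and the monodromy along a meridian of $\Delta$ is the Dehn twist $\tau_v$ in a vanishing sphere $v$.
The twists in a distinguished basis of vanishing spheres generate $G_f$.
Since a node has a simultaneous resolution after a double base change, $\tau_v^2 = 1$ in $\Mod(M)$; see \cite{Sei}.
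Hence, $G_f$ is a quotient of
\[ P_f = \pi_1(S \smallsetminus \Delta) \big/ \langle\!\langle \text{squares of meridians} \rangle\!\rangle. \]

Put $L = \Hh_2(M)$ and $L^\vee = \Hh_2(M,\partial M) = \Hom(L,\Z)$, and let $j \colon L \to L^\vee$ be the natural map.
A class $\varphi \in \Mod^{\tp}(M)$ has a \emph{variation} $\var(\varphi) \colon L^\vee \to L$, which sends a relative cycle $c$ to $\varphi(c) - c$.
One has
\[ \var(\varphi\varphi') = \var(\varphi) + \var(\varphi') + \var(\varphi) \circ j \circ \var(\varphi') \quad\text{and}\quad \var(\tau_v)(\xi) = \xi(v)\,v. \]
By the first formula,
\[ \varphi \cdot (l,\xi) = \bigl(l + \var(\varphi)(\xi + jl),\, \xi\bigr) \]
defines a representation of $\Mod^{\tp}(M)$ on $\widehat L = L \oplus L^\vee$.
Give $\widehat L$ the symmetric form
\[ \bigl((l,\xi).(l',\xi')\bigr) = (l.l') + \xi(l') + \xi'(l). \]
By the second formula, $\tau_v$ acts on $\widehat L$ as the reflection $s_v \colon u \mapsto u + (u.v)v$.

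\begin{thm}[Orson--Powell \cite{OP}]\label{thm:OP}
Let $N$ be a compact, simply connected, oriented $4$-manifold with non-empty connected boundary.
An element of $\Mod^{\tp}(N)$ with zero variation is trivial.
\end{thm}

If $L$ is non-degenerate, then $j$ has finite cokernel, so $\var(\varphi)$ is determined by $\var(\varphi) \circ j = \varphi_* - \mathrm{id}$.
In that case, $\Mod^{\tp}(M)$ embeds into $\Oo(L)$.

\subsection{Log canonical singularities}\label{subsect:lc}

The tree $T_{p,q,r}$ has three arms with $p$, $q$, and $r$ vertices, each count including the common vertex $0$.
Its root lattice $Q$ has a basis $(\alpha_i)$ indexed by the vertices, with $(\alpha_i.\alpha_i) = -2$.
For $i \neq k$, the product $(\alpha_i.\alpha_k)$ is $1$ if $i$ and $k$ are adjacent and $0$ otherwise.
The Coxeter group $W$ acts faithfully on $Q$.

\begin{thm}[Brieskorn \cite{Bri71}; Looijenga \cite{Loo78,Loo81}, van der Lek \cite{vdL}]\label{thm:artin}
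If $f$ is simple, then $\pi_1(S \smallsetminus \Delta)$ is the Artin group of the corresponding Dynkin diagram, and $P_f$ is its Weyl group.
If $f$ is of type $T_{p,q,r}$, then $\pi_1(S \smallsetminus \Delta)$ is the extended Artin group of the tree $T_{p,q,r}$, and $P_f$ is isomorphic to the extended Coxeter group $Q \rtimes W$.
\end{thm}

We only need the abstract isomorphism type of $P_f$.

\begin{prop}\label{prop:lc}
If $f$ is log canonical, the surjections $P_f \to G_f \to G_f^{\tp}$ are isomorphisms.
\end{prop}

\begin{proof}
Let $R$ be the image of $G_f^{\tp}$ in the automorphism group of $\widehat L$.
We will show that $R$ is abstractly isomorphic to $P_f$.
This suffices: $R$ is finitely generated and linear, hence Hopfian by Malcev's theorem, so the surjection $P_f \to R$ must then be injective.

If $f$ is simple, $L$ is a definite root lattice and $R$ is generated by the reflections in its simple roots.
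Thus, $R$ is the Weyl group.

Let $f$ be of type $T_{p,q,r}$.
By Gabrielov \cite{Gab}, $L = Q \oplus \Z\delta$ with $\delta$ in the radical of $L$, and the $\alpha_i$ together with $\alpha_0 + \delta$ form a distinguished basis.
The reflections $s_{\alpha_i}$ of $\widehat L$ satisfy the Coxeter relations and hence define an action of $W$.
For $\beta \in Q$, consider the Eichler transformation
\[ E_\beta(u) = u + (u.\delta)\beta - (u.\beta)\delta - \tfrac12(\beta.\beta)(u.\delta)\delta \]
of $\widehat L$.
Direct computation gives
\[ E_\beta E_{\beta'} = E_{\beta+\beta'}, \qquad wE_\beta w^{-1} = E_{w\beta} \quad (w \in W), \qquad s_{\alpha_0+\delta}\,s_{\alpha_0} = E_{\alpha_0}. \]
All $\alpha_i$ lie in one $W$-orbit.
Therefore, $(\beta,w) \mapsto E_\beta w$ is a homomorphism from $Q \rtimes W$ onto $R$.

Let $\delta^* \in L^\vee$ vanish on $Q$ and take the value $1$ on $\delta$.
Then $W$ fixes $\delta^*$, and
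\[ E_\beta w(\delta^*) = \delta^* + \beta - \tfrac12(\beta.\beta)\delta. \]
If $E_\beta w$ is the identity, it follows that $\beta = 0$.
Then $w = 1$ because $W$ acts faithfully on $Q$.
Hence, $R \simeq Q \rtimes W \simeq P_f$.
\end{proof}

\subsection{Three exceptional singularities}\label{subsect:exceptional}

Let $f_0$ be one of the polynomials in \eqref{eq:table}, with Milnor fiber $M_0$ and Milnor number $\mu_0$.
A monomial basis of its Jacobian ring has $\mu_0 - 1$ members $m_k$ of weight less than $d$.
Set $F_s = f_0 + \sum s_k m_k$ for $s \in S^- = \C^{\mu_0-1}$.
The group $\C^*$ acts with positive weights on $\C^3$ and on $S^-$, and $F_{\lambda \cdot s}(\lambda \cdot p) = \lambda^d F_s(p)$.

Let $\Delta^- \subset S^-$ be the locus where $V_s = \{F_s = 0\}$ is singular.
It is an irreducible hypersurface whose general point corresponds to a surface with one node.
For $s \notin \Delta^-$, the surface $V_s$ is diffeomorphic to the interior of $M_0$.
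The $\C^*$-action identifies $\pi_1(S^- \smallsetminus \Delta^-)$ with the local fundamental group at the origin.
As $S^-$ contains Morsifications of $f_0$, the monodromy homomorphism $\pi_1(S^- \smallsetminus \Delta^-) \to G_{f_0}$ is surjective.

The form $\omega_s = \Res(dx \wedge dy \wedge dz/F_s)$ on $V_s$ has a class in $\Hh^2(V_s,\C) \simeq L_0 \otimes \C$, its \emph{period}.
The surfaces $V_s$ are open subsets of K3 surfaces, and the Torelli theorem leads to the following result.

\begin{thm}[Pinkham \cite{Pin}, Brieskorn \cite{Bri81}, Looijenga \cite{Loo84}]\label{thm:period}
The image of $G_{f_0}$ in $\Oo(L_0)$ is $\Gamma$.
For the appropriate choice of the component $\Omega$, the period map is a $\Gamma$-equivariant isomorphism from the associated $\Gamma$-covering of $S^- \smallsetminus \Delta^-$ onto
\[ \Omega^\circ = \Omega \smallsetminus \bigcup_{v \in L_0,\ (v.v) = -2} v^\perp. \]
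It extends to an isomorphism from the locus in $S^-$ of surfaces with at most rational double points onto $\Omega/\Gamma$.
\end{thm}

For the other exceptional unimodal singularities, further hyperplanes have to be removed from $\Omega$.

\begin{prop}\label{prop:cover}
The monodromy induces a surjection $\rho \colon \widetilde\Gamma \to G_{f_0}$ which is compatible with the projections to $\Gamma$ and satisfies $\rho(\zeta) = \psi^{\pm d}$.
Moreover, $\widetilde\Gamma$ is generated by a single conjugacy class of involutions.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:period}, $\pi_1(S^- \smallsetminus \Delta^-)$ is the group of all lifts of elements of $\Gamma$ to the universal cover of $\Omega^\circ$.
It therefore surjects onto $\widetilde\Gamma$, with the same kernel as $\pi_1(\Omega^\circ) \to \pi_1(\Omega)$.
This kernel is normally generated by the meridians of the hyperplanes $v^\perp$.
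At a general point of $v^\perp$, the map $\Omega \to \Omega/\Gamma$ is locally the quotient by $s_v$.
Hence, these meridians map to squares of meridians of $\Delta^-$, which are trivial in $G_{f_0}$.
This gives $\rho$.

As $S^-$ is simply connected and $\Delta^-$ is irreducible, the meridians of $\Delta^-$ generate $\pi_1(S^- \smallsetminus \Delta^-)$ and are all conjugate.
Their squares are trivial in $\widetilde\Gamma$, which proves the last assertion.

Finally, $d = w_1 + w_2 + w_3 + 1$ in all three cases.
So the isomorphism $V_s \to V_{\lambda \cdot s}$ pulls $\omega_{\lambda \cdot s}$ back to $\lambda^{-1}\omega_s$.
An orbit of the unit circle thus lifts to a generator of $\pi_1(\Omega)$.
The orbit through $F_s = f_0 - \varepsilon$ is $f_0 - \lambda^d\varepsilon$, and its monodromy is $\psi^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Parts (1) and (2) follow from Theorem~\ref{thm:artin} and Proposition~\ref{prop:lc}.
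In (3), the kernel of $\rho$ is contained in $\langle\zeta\rangle$.
The singularities \eqref{eq:table} are weighted homogeneous and minimally elliptic, and \cite{KLMM1} proves that the boundary Dehn twist $\psi^d$ has infinite order in $\Mod(M_0)$.
Hence, $\rho$ is injective.
Since $L_0$ is non-degenerate, Theorem~\ref{thm:OP} gives $G_{f_0}^{\tp} \simeq \Gamma$.
\end{proof}

\begin{rem}
The injectivity of $\rho$, and with it \cite{KLMM1}, is not used in the proof of Theorem~\ref{thm:main}.
\end{rem}

\section{Bundles of Milnor fibers}\label{sect:bundles}

In this section, $f$ is an arbitrary isolated singularity with Milnor fiber $M$, and $B$ is a closed, connected, oriented surface.

\subsection{Compactification}

\begin{lem}\label{lem:compactify}
There is a smooth surface $X \subset \PP^3$ of degree $n \equiv 0 \bmod 4$, a smooth hyperplane section $C \subset X$, and an orientation-preserving embedding $M \subset X \smallsetminus C$.
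The surface $X$ is simply connected and spin, and $b^+(X) \equiv 3 \bmod 4$.
\end{lem}

\begin{proof}
By finite determinacy, we may assume that $f$ is a polynomial.
The Milnor fiber is the intersection of $\{f = \varepsilon\}$ with a closed ball.
Choose $n \geq \deg f$ divisible by $4$, and let $g$ be a general polynomial of degree $n$ close to $f - \varepsilon$.
The closure $X$ of $\{g = 0\}$ and its curve at infinity $C$ are smooth.
The part of $X$ in the ball is diffeomorphic to $M$.

We have $K_X = (n-4)C$, so $X$ is spin.
Furthermore, $b^+(X) = 2\binom{n-1}{3} + 1$, and $\binom{n-1}{3}$ is odd because $n - 1 \equiv 3 \bmod 4$.
\end{proof}

\subsection{A constraint on smooth bundles}

The input from gauge theory is the following.

\begin{thm}[{Baraglia--Konno \cite[Cor.~1.3]{BK1}}]\label{thm:BK}
Let $X$ be a closed, oriented, smooth $4$-manifold with $b_1(X) = 0$ and $b^+(X) \equiv 3 \bmod 4$.
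Let $\mathfrak s$ be a spin$^c$ structure on $X$ with odd Seiberg--Witten invariant.
Let $\pi \colon \mathcal X \to B$ be a smooth bundle with fiber $X$, with a spin$^c$ structure on the vertical tangent bundle that restricts to $\mathfrak s$.
Then the index $D \in K(B)$ of the family of Dirac operators satisfies
\[ c_1(D) \equiv w_2\bigl((\mathrm R^2\pi_*\R)^+\bigr) \bmod 2. \]
\end{thm}

\begin{prop}\label{prop:constraint}
Let $L' \subseteq \Hh_2(M)$ be a non-degenerate sublattice.
Let $\theta \colon \pi_1(B) \to \Mod(M)$ be a homomorphism such that $\var(\theta(\gamma))$ has image in $L'$ for all $\gamma$.
Then $\theta$ preserves $L'$ and defines a flat bundle $\mathcal V$ with fiber $L' \otimes \R$.
If $\mathcal V^+$ is orientable, then $w_2(\mathcal V^+) = 0$.
\end{prop}

\begin{proof}
The first assertion follows from $\varphi_* = \mathrm{id} + \var(\varphi) \circ j$.
Since $B$ is a $2$-complex, $\theta$ is the monodromy of a smooth bundle with fiber $M$ and structure group $\Diff(M,\partial M)$.
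Take $X$ and $C$ as in Lemma~\ref{lem:compactify}.
Gluing in the product $(X \smallsetminus \operatorname{int} M) \times B$, we obtain a smooth bundle $\pi \colon \mathcal X \to B$ with fiber $X$.
It is a product near $C \times B$.

Let $T$ be its vertical tangent bundle.
The class $w_2(T)$ vanishes on the fiber, and $\Hh^1(X,\Z/2) = 0$, so $w_2(T)$ is pulled back from $B$.
On a constant section inside $C \times B$, the bundle $T$ is trivial.
Thus, $w_2(T) = 0$, and we may choose a spin structure on $T$.
Twist it by the line bundle whose first Chern class $\ell$ is Poincar\'e dual to $\frac{n-4}{2}[C \times B]$.
On $X$, the resulting spin$^c$ structure has first Chern class $K_X$.
Its Seiberg--Witten invariant is $\pm 1$ because $X$ is K\"ahler with $b^+ > 1$ \cite{Wit}.

The index theorem for families gives
\[ \int_B c_1(D) = \int_{\mathcal X} \Bigl( \frac{\ell^3}{6} - \frac{\ell\, p_1(T)}{24} \Bigr) = \frac{n-4}{2} \int_{C \times B} \Bigl( \frac{\ell^2}{6} - \frac{p_1(T)}{24} \Bigr). \]
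The restrictions of $\ell$ and $T$ to $C \times B$ are pulled back from $C$, which has real dimension $2$.
So the last integral is zero.
Theorem~\ref{thm:BK} now shows that $w_2\bigl((\mathrm R^2\pi_*\R)^+\bigr) = 0$.

Being non-degenerate, $L'$ injects into $\Hh_2(X)$, and $\Hh_2(X,\R) = L'_\R \oplus (L'_\R)^\perp$.
Let $\varphi$ be the extension of some $\theta(\gamma)$ to $X$ by the identity.
For every $u \in \Hh_2(X,\R)$, the difference $\varphi_* u - u$ comes from the image of the variation and hence lies in $L'_\R$.
As $\varphi_*$ preserves $(L'_\R)^\perp$, it acts trivially there.
Consequently, $(\mathrm R^2\pi_*\R)^+$ is the sum of $\mathcal V^+$ and a trivial bundle, and $w_2(\mathcal V^+) = 0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Initial reduction}\label{subsect:reduction}

It is classical that every singularity which is not log canonical deforms to one in \eqref{eq:table}.
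We need this in a form that keeps track of smooth monodromy.

\begin{lem}\label{lem:weights}
Suppose that $f$ is not log canonical.
Then in suitable coordinates, and for one of the weight systems in \eqref{eq:table}, every monomial of $f$ has weight at least $d$.
\end{lem}

\begin{proof}
We follow Arnold's classification \cite[\S\S 15--16]{AGV1}.
A singularity of corank at most $1$ is simple.
In corank $2$, write $f = x^2 + g(y,z)$ with $\ord g \geq 3$.
If the cubic part of $g$ is non-zero and not a cube, then $f$ is of type $D_k$.

If it is a non-zero cube, we can arrange that $g = y^3 + a(z)y + b(z)$.
When $\ord a \leq 4$ or $\ord b \leq 6$, the singularity is $E_6$, $E_7$, $E_8$, or $T_{2,3,r}$.
So $\ord a \geq 5$ and $\ord b \geq 7$, and the weights of $E_{12}$ work.

Next, let $\ord g \geq 4$.
If the quartic part of $g$ is non-zero and has no triple factor, then $f$ is of type $T_{2,q,r}$.
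So we may assume that the quartic part is divisible by $y^3$, and the weights of $Z_{11}$ work.

Finally, let $f$ have corank $3$.
If its cubic part defines a reduced plane curve with at most nodes, then $f$ is of type $T_{p,q,r}$.
Otherwise, a linear change of coordinates brings the cubic part into the form $c\,x^2z + h(x,y)$ with $c \in \C$.
Then the weights of $Q_{10}$ work.
\end{proof}

\begin{lem}\label{lem:embedding}
Suppose that $f$ is not log canonical.
Then for some $f_0$ in \eqref{eq:table}, there is an orientation-preserving embedding $M_0 \subset M$ such that the extension by the identity $\iota \colon \Mod(M_0) \to \Mod(M)$ maps $G_{f_0}$ into $G_f$.
\end{lem}

\begin{proof}
Take the coordinates and weights of Lemma~\ref{lem:weights}, and let $f_0$ be the corresponding polynomial.
Its three monomials are the only ones of weight $d$.
For small general $t$, all three occur in $g = f + tf_0$.
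After rescaling the coordinates, $g$ is the sum of $f_0$ and terms of higher weight.
Thus, $g_\varepsilon(p) = \varepsilon^{-d}g(\varepsilon \cdot p)$ converges to $f_0$ on compact sets as $\varepsilon \to 0$.

Fix a Milnor ball $\mathbb B$ for $f_0$, a disc $\mathbb D \subset \C$ around $0$, and a small general linear form $l$.
We choose them so that $f_0 + l$ has $\mu_0$ non-degenerate critical points in $\mathbb B$ with distinct values in the interior of $\mathbb D$, and so that its levels over $\mathbb D$ are transverse to $\partial\mathbb B$.
For small $\varepsilon$, the function $g_\varepsilon + l$ on $\mathbb B$ defines an isomorphic Lefschetz fibration over $\mathbb D$.
Scaling back, we find that
\[ h(p) = g(p) + \varepsilon^d\, l(\varepsilon^{-1} \cdot p) \]
defines this Lefschetz fibration on $\varepsilon \cdot \mathbb B$ over $\varepsilon^d\mathbb D$.
Since $d > w_i$, the function $h$ is also a small perturbation of $f$ on a Milnor ball of $f$.
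Adding a much smaller general linear form, we may assume that all its critical points there are non-degenerate and have distinct values.

For a regular value $c \in \varepsilon^d\mathbb D$ of $h$, the level $h^{-1}(c)$ in the Milnor ball of $f$ is a copy of $M$, and its part in $\varepsilon \cdot \mathbb B$ is a copy of $M_0$.
Join $c$ to the $\mu_0$ critical values coming from $\varepsilon \cdot \mathbb B$ by a distinguished system of paths in $\varepsilon^d\mathbb D$ that avoids all other critical values.
The associated Dehn twists generate $G_{f_0}$.
Over a thin disc around any one of the paths, the part of the family outside $\varepsilon \cdot \mathbb B$ is a trivial bundle.
Therefore, the image of each twist under $\iota$ is the monodromy of a loop of regular values of $h$.
By versality, it lies in $G_f$.
\end{proof}

\subsection{The surface group}

Let $f_0$, $L_0$, and $\widetilde\Gamma$ be as in \eqref{eq:table}.

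\begin{lem}\label{lem:surface}
There are $a_1,b_1,\dots,a_g,b_g \in \widetilde\Gamma$ with $\prod_i [a_i,b_i] = \zeta$.
Their images in $\Gamma$ define a flat bundle $\mathcal V$ with fiber $L_0 \otimes \R$ over the closed oriented surface $B$ of genus $g$.
The plane bundle $\mathcal V^+$ is orientable and has Euler number $\pm 1$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:cover}, the abelianization of $\widetilde\Gamma$ has order at most $2$.
The determinant on $L_0$ is non-trivial on reflections, so its kernel is the commutator subgroup.
This kernel contains $\zeta$, which proves the first assertion.

Sending $\omega \in \Omega$ to the plane with oriented basis $(\operatorname{Re}\omega, \operatorname{Im}\omega)$ and to the vector $\operatorname{Re}\omega$ identifies $\Omega$ with the space of positive planes in $L_0 \otimes \R$ together with a non-zero vector in them.
As $\Gamma$ preserves $\Omega$, the bundle $\mathcal V^+$ is oriented.
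The space of positive planes is contractible.
Hence, the flat $\Omega$-bundle associated with $\mathcal V$ is fiber homotopy equivalent to the circle bundle of $\mathcal V^+$.
The obstruction to a section of the former is the product of the commutators of lifts of the monodromies to the universal cover of $\Omega$; cf.\ \cite{Mil}.
This product is the generator $\zeta$ of $\pi_1(\Omega)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:bundle}]
Proposition~\ref{prop:lc} shows that (1) implies (2), and (2) clearly implies (3).
Assume now that $f$ is not log canonical.

Choose $M_0 \subset M$ as in Lemma~\ref{lem:embedding} and $a_i,b_i$ as in Lemma~\ref{lem:surface}.
The class $\rho(\zeta)$ acts trivially on the non-degenerate lattice $L_0$.
By Theorem~\ref{thm:OP}, it is trivial in $\Mod^{\tp}(M_0)$, and so $\iota\rho(\zeta)$ is trivial in $\Mod^{\tp}(M)$.
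The images of $\iota\rho(a_i)$ and $\iota\rho(b_i)$ therefore define a homomorphism
\[ \theta^{\tp} \colon \pi_1(B) \to G_f^{\tp}. \]

We claim that $\theta^{\tp}$ has no lift $\theta \colon \pi_1(B) \to \Mod(M)$.
The lattice $L_0$ injects into $\Hh_2(M)$ because it is non-degenerate.
Each $\theta^{\tp}(\gamma)$ has a representative supported in $M_0$, so its variation has image in $L_0$.
The variation only depends on the topological isotopy class.
Thus, a lift $\theta$ would satisfy the hypothesis of Proposition~\ref{prop:constraint} with $L' = L_0$, and its flat bundle would be the bundle $\mathcal V$ of Lemma~\ref{lem:surface}.
The proposition gives $w_2(\mathcal V^+) = 0$, whereas $\mathcal V^+$ has odd Euler number.
This proves the claim.

In particular, (3) fails for $f$, which completes the proof of Theorem~\ref{thm:main}.
Since $B$ is a $2$-complex, $\theta^{\tp}$ is the monodromy of a bundle with structure group $\Homeo(M,\partial M)$.
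By the claim, this bundle has the properties stated in Corollary~\ref{cor:bundle}.
\end{proof}

\begin{rem}
The proof exhibits an exotic element.
If $\iota\rho(\zeta)$ were trivial, the classes $\iota\rho(a_i)$ and $\iota\rho(b_i)$ would define a lift of $\theta^{\tp}$.
So the Dehn twist along the Seifert fibered hypersurface $\partial M_0 \subset M$ is an exotic element of $G_f$.
It is a product of $d\mu_0$ Dehn twists in vanishing spheres.
The argument does not determine its order.
\end{rem}

\end{document}
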